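\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Uniform Sublevel Set Estimates and Tarry's Problem]
{Uniform Sublevel Set Estimates over Global Domains and Tarry's Problem}
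\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Newton polyhedron gives the growth rate of the sublevel sets of a non-degenerate polynomial, with constants that depend on the polynomial. We prove estimates whose constants depend only on the dimension $d$ and the degree $k$. For $k\ge 2d$, the measure of $\{x\in\R^d:|P(x)|\le1\}$ and the oscillatory integral with phase $P$ are bounded by the scale invariant power of the discriminant of the top degree part of $P$. This extends Bean's inequality for binary forms to any number of variables. For $k\ge 2d+2$, we prove that the convergence exponent in the $d$-dimensional Tarry problem is $\binom{k+d}{d+1}+d$. Both results come from a lower bound for Vandermonde determinants on sets that do not concentrate near a hyperplane.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
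Sublevel sets and oscillatory integrals are usually estimated for one phase at a time. In many applications, particularly in number theory, the phase varies and one has to know how the constants depend on it. We study this dependence for real polynomials of degree at most $k$ in $d\ge2$ variables,
$$P(x)=F(x)+(\text{terms of degree less than }k),$$
where $F$ is a form of degree $k$. The global sublevel set of $P$ is
$$S(P):=\{x\in\R^d:|P(x)|\le1\}.$$

\subsection{Main Questions}
For the model phase $P(x)=c_1x_1^k+\cdots+c_dx_d^k$ with $k>d$, rescaling the variables gives
\begin{equation}\label{model}
|S(\lambda P)|\approx|c_1\cdots c_d|^{-1/k}\lambda^{-d/k}\qquad\text{for all }\lambda>0.
\end{equation}
The left side is unchanged by affine changes of variables that preserve volume. This suggests the following questions.

\begin{question}\label{q1}
Which affine invariant of a general $P$ takes the place of $c_1\cdots c_d$ in the upper bound of \eqref{model}, with a constant depending only on $d$ and $k$?
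\end{question}
\begin{question}\label{q2}
Does the same invariant control $\int_De^{i\lambda P(x)}dx$ over global domains $D$?
\end{question}
\begin{question}\label{q3}
With no hypothesis on the phase, how large is the set of $P$ for which $|S(P)\cap[0,1]^d|\ge\delta$? For which $p$ is the function
\begin{equation}\label{tarry}
I(\xi):=\int_{[0,1]^d}\exp\Big(i\sum_{1\le|\mathfrak m|\le k}\xi_{\mathfrak m}x^{\mathfrak m}\Big)dx
\end{equation}
in $L^p(d\xi)$?
\end{question}
The last question is the \emph{convergence exponent problem} for the singular integral of Tarry's problem. For even $p$, the integral $\int|I|^p$ is the archimedean factor in the expected asymptotic formula for the number of solutions of the Parsell--Vinogradov system.

\subsection{Known Estimates}
Varchenko \cite{V} computed the local indices of a non-degenerate phase from its Newton polyhedron. J.~Kim \cite{Kim} did the same on $\R^d$ and on the domains $D_B=\{x:|x^{\mathfrak b}|\le1,\ \mathfrak b\in B\}$, $B\subset\mathbb Q^d$ finite, under a normal crossing hypothesis. In both works the constants depend on the phase, and the hypotheses depend on the coordinates.

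Uniform estimates under a lower bound for a derivative are due to Carbery, Christ and Wright \cite{CCW} and to Phong, Stein and Sturm \cite{PSS}; see also \cite{CW}. If only $F$ is known, the available derivatives have order $k$, and one obtains the decay $\lambda^{-1/k}$ on a cube. Gressman \cite{Gr} obtained better exponents from pointwise lower bounds for nonlinear differential expressions.

For binary forms of degree $k\ge3$, Bean \cite{Be} answered Question \ref{q1} by proving
$$|S(F)|\le C\,|\mathrm{Disc}\,F|^{-1/(k(k-1))}.$$
Bean and Thunder \cite{BT} extended this to products of linear forms, and Thunder \cite{Th} proved Schmidt's conjecture on decomposable form inequalities. These arguments use the linear factors of $F$. A general form in three or more variables has none, and we know of no earlier inequality of this kind for such forms.

The exponent in Question \ref{q3} was found for $d=1$ by Arkhipov, Karatsuba and Chubarikov \cite{AKC}, and for $k=2$ by Mockenhaupt \cite{Mo}. Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ} found it for $d=2$. For $d,k\ge3$ we know only of upper and lower bounds that do not match; see \cite{ACK,BGZZ}.

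\subsection{Model Result}
Let $\Delta(F)$ be the resultant of $\partial_1F,\dots,\partial_dF$. Up to a numerical factor, it is the discriminant of $F$. Our answers are as follows.
\begin{itemize}
\item[{\bf A 1.1}] If $k\ge2d$, then $|S(\lambda P)|\le C_{d,k}\,|\Delta(F)|^{-1/(k(k-1)^{d-1})}\lambda^{-d/k}$.
\item[{\bf A 1.2}] If $k\ge2d$, the same bound holds for $|\int_{\R^d}e^{i\lambda P}dx|$ and for the integrals over the domains $D_B$.
\item[{\bf A 1.3}] If $k\ge2d+2$, then $I\in L^p$ if and only if $p>\binom{k+d}{d+1}+d$.
\end{itemize}
We do not settle the smaller degrees; see Section \ref{small}.

\subsection{Curved Sublevel Sets}
The examples that make these results sharp have sublevel sets comparable to ellipsoids. The difficulty is to show that curved sublevel sets do no worse. We do this without resolving singularities.

After an affine normalization, we pass to a subset $A$ of the sublevel set that does not concentrate near any hyperplane. Random points of $A$ span a random flag of affine subspaces. Let $a_l$ be the entropy deficit of the step from dimension $l$ to dimension $l-1$. This step contributes at least $a_l/l$ to $\log(1/|A|)$. It costs only about $a_l/(l+1)$ in the normalized logarithm of a Vandermonde determinant with nodes in $A$. The difference pays for the size of $\nabla P$ in {\bf A 1.1}, and for the number of possible shapes of $A$ in {\bf A 1.3}.

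Several ingredients are borrowed. The normalization is Wolff's two-ends reduction \cite{Wo}, applied to convex sets; compare the use of convex sets and random simplices in \cite{Ob,Gr2}. Interpolation along hyperplanes goes back to Radon \cite{Ra}. The gain for sets that do not concentrate is analogous to Aubin's improvement of the Moser--Trudinger inequality \cite{Au}. The resultant enters through a formula of DeMarco and Rumely \cite{DR}. The reduction of oscillatory integrals, and of Tarry's problem, to sublevel sets is from \cite{BGZZ}.

\medskip\noindent{\bf Notation}. The closed unit ball of $\R^d$ is $\B$. A convex body is a compact convex set with non-empty interior. We write $\PP_m$ for the real polynomials of degree at most $m$, with Lebesgue measure on the coefficients, and $\|P\|$ for the largest modulus of a coefficient. Put
$$N_m:=\dim\PP_m=\binom{m+d}{d},\qquad K_m:=\sum_{|\mathfrak m|\le m}\mathfrak m_1=\binom{m+d}{d+1}=\frac{mN_m}{d+1},$$
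and $N:=N_k$, $K:=K_k$. For an affine map $g$, we denote by $\det g$ the determinant of its linear part. The map $P\mapsto P\circ g$ has determinant $(\det g)^{K_m}$ on $\PP_m$. We write $\vol(x_0,\dots,x_l)$ for the $l$-dimensional volume of the parallelepiped with edges $x_1-x_0,\dots,x_l-x_0$; it is symmetric in $x_0,\dots,x_l$. The constants in $\lesssim$, $\approx$, $O(\cdot)$ and $C$ depend only on $d$, $k$ and the auxiliary parameters $\epsilon,\theta$, unless otherwise stated.

\medskip\noindent{\bf Organization}. Section \ref{S2} introduces the normalized discriminant and lists the results that we quote. Section \ref{S3} states the main theorems. Section \ref{S4} contains two lemmas on convex bodies. Sections \ref{S5} and \ref{S6} construct the random flags and the interpolation nodes. Section \ref{S7} treats one piece of a sublevel set, and Section \ref{S8} sums over the pieces. The main theorems are proved in Section \ref{S9}.

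\section{Global Integrals and Discriminants}\label{S2}

\subsection{Two Obstructions}
Let $d\ge3$, let $k$ be even, and put $P_M(x)=(|x|^2-M)^{k/2}$ with $M\gg1$. Then $S(P_M)$ is a spherical shell of radius $M^{1/2}$ and thickness about $M^{-1/2}$.
\begin{itemize}
\item[(F1)] The top degree part $|x|^k$ is positive definite, but $|S(P_M)|\approx M^{(d-2)/2}\to\infty$. So a uniform estimate must take account of the complex singular points of $F$.
\item[(F2)] Every ellipsoid in $S(P_M)$ has volume $O(M^{-1/2})$. So the boxes supplied by a Newton polyhedron miss nearly all of $S(P_M)$, in every affine coordinate system.
\end{itemize}

\subsection{The Normalized Discriminant}
The resultant of $d$ forms of degree $e$ in $d$ variables is an integer polynomial in their coefficients. It vanishes exactly when the forms have a common zero in $\C^d\setminus\{0\}$, and it is normalized by $\Res(x_1^e,\dots,x_d^e)=1$; see \cite[Chapter 13]{GKZ}.

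\begin{definition}
For $P\in\PP_k$ with degree $k$ part $F$, set
$$\Delta(F):=\Res(\partial_1F,\dots,\partial_dF),\qquad \DD(P):=|\Delta(F)|^{1/(k(k-1)^{d-1})}.$$
We call $F$ \emph{nonsingular} if $\Delta(F)\neq0$.
\end{definition}
The transformation rules for resultants give
\begin{equation}\label{cov}
\DD(P\circ g)=|\det g|\,\DD(P),\qquad \DD(\lambda P)=\lambda^{d/k}\DD(P)
\end{equation}
for affine $g$ and $\lambda>0$. Thus $\DD(P)|S(P)|$ is an affine invariant. For the model phase in \eqref{model}, $\DD(P)=k^{d/k}|c_1\cdots c_d|^{1/k}$.

\subsection{Quoted Results}
For $z_1,\dots,z_{N_m}\in\C^d$, let $V_m(z_1,\dots,z_{N_m}):=|\det(z_j^{\mathfrak m})_{j,\,|\mathfrak m|\le m}|$. The transfinite diameter of a compact set $E\subset\C^d$ is
$$d_\infty(E):=\lim_{m\to\infty}\Big(\sup_{z_j\in E}V_m\Big)^{1/(dK_m)}.$$
By Hadamard's inequality, the polydisc $E_R=\{z:\max_\nu|z_\nu|\le R\}$ has $d_\infty(E_R)\le R$.

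\begin{theorem}[DeMarco--Rumely \cite{DR}]\label{DR}
Let $G:\C^d\to\C^d$ be a polynomial map of degree $e$, and suppose that its degree $e$ part $G^h$ has $\Res(G^h)\ne0$. Then for compact $E\subset\C^d$,
$$d_\infty(G^{-1}E)=|\Res(G^h)|^{-1/(de^d)}\,d_\infty(E)^{1/e}.$$
\end{theorem}

\begin{theorem}[Basu--Guo--Zhang--Zorin-Kranich \cite{BGZZ}]\label{BG}
Let $\phi:[0,1]^d\to\R$ be a bounded semialgebraic function of complexity at most $\kappa$. Then
$$\Big|\int_{[0,1]^d}e^{i\phi}dx\Big|\le C_{d,\kappa}\sup_{\mu\in\R}\big|\{x\in[0,1]^d:\mu\le\phi(x)\le\mu+1\}\big|.$$
\end{theorem}

We also use four classical facts.

\smallskip\noindent\emph{The Remez inequality} \cite{BGa}. If $P\in\PP_k$ and $|S(P)\cap\B|\ge\eta$, then $\|P\|\lesssim\eta^{-k}$.

\smallskip\noindent\emph{The Blaschke--Petkantschin formula} \cite[Section 7.2]{SW}. Let $L$ be a Euclidean space of dimension $l\ge1$. Its affine hyperplanes $H=\{x:n\cdot x=b\}$, $|n|=1$, carry a measure $dH$, a constant multiple of $dn\,db$, such that
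\begin{equation}\label{BP}
dx_0\cdots dx_{l-1}=\vol(x_0,\dots,x_{l-1})\,d_Hx_0\cdots d_Hx_{l-1}\,dH.
\end{equation}
Here $H$ is the affine span of $x_0,\dots,x_{l-1}$, and $d_Hx$ is Lebesgue measure on $H$. For $l=1$, hyperplanes are points, $dH$ is length, and $\vol(x_0)=1$.

\smallskip\noindent\emph{The Gibbs inequality}. For a probability density $f$ and a function $q\ge0$, Jensen's inequality gives
\begin{equation}\label{gibbs}
\int f\log q\le\int f\log f+\log\int q.
\end{equation}
In particular, the entropy $h(f)=-\int f\log f$ is at most the logarithm of the measure of the support of $f$.

\smallskip\noindent\emph{Han's inequality} \cite[Chapter 17]{CT}. If $f$ is a symmetric density of $l+1$ variables with bounded support, and $f'$ is the marginal density of the first $l$, then $h(f')/l\ge h(f)/(l+1)$.

\section{Statements of Main Theorems}\label{S3}

\subsection{Main Results}
\begin{main}[Sublevel Set]\label{M1}
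Let $k\ge2d$, and let $P\in\PP_k$ satisfy $\DD(P)\ne0$. There is $C$, depending only on $d$ and $k$, with the following properties.
\begin{itemize}
\item[(A)] For every $\lambda>0$,
$$|\{x\in\R^d:|\lambda P(x)|\le1\}|\le C\,\DD(P)^{-1}\lambda^{-d/k}.$$
\item[(B)] If $\DD(P)|S(P)|=s>0$, there is an affine map $g$ with $|\det g|=\DD(P)^{-1}$ and $\|P\circ g\|\le Cs^{-C}$.
\end{itemize}
\end{main}

\begin{remark}
By \eqref{cov}, no other power of $\Delta(F)$ or of $\lambda$ is possible in (A). The model \eqref{model} attains the bound. Part (B) says that, modulo affine maps, the near extremizers form a bounded family.
\end{remark}

\begin{corollary}[Integer Forms]\label{cor}
Let $k\ge2d$.
\begin{itemize}
\item[(A)] Every nonsingular form $F$ of degree $k$ with integer coefficients satisfies $|S(F)|\le C_{d,k}$.
\item[(B)] For each $s>0$, those with $|S(F)|\ge s$ form finitely many $SL_d(\mathbb Z)$-orbits.
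\end{itemize}
\end{corollary}

\begin{main}[Oscillatory Integral]\label{M2}
Let $k\ge2d$, and let $P\in\PP_k$ satisfy $\DD(P)\ne0$. Let $D\subset\R^d$ be a semialgebraic set of complexity at most $\kappa$, for instance $\R^d$ or $D_B$. Then for all $\lambda,R>0$,
$$\Big|\int_{D\cap[-R,R]^d}e^{i\lambda P(x)}dx\Big|\le C_{d,k,\kappa}\,\DD(P)^{-1}\lambda^{-d/k},$$
and the integral has a limit as $R\to\infty$.
\end{main}

The third theorem makes no assumption on the phase. Put
$$\Xi_\delta:=\{P\in\PP_k:|S(P)\cap[0,1]^d|\ge\delta\}.$$

\begin{main}[Tarry's Problem]\label{M3}
Let $k\ge2d+2$ and $p_0:=\binom{k+d}{d+1}+d$.
\begin{itemize}
\item[(A)] For $0<\delta\le1$ and $\epsilon>0$, we have $\delta^{-p_0}\lesssim|\Xi_\delta|\lesssim_\epsilon\delta^{-p_0-\epsilon}$.
\item[(B)] The function $I$ in \eqref{tarry} belongs to $L^p(\R^{N-1})$ if and only if $p>p_0$.
\end{itemize}
\end{main}

For $d=1$ and $d=2$, the formula for $p_0$ gives the known exponents $\frac12k(k+1)+1$ and $\frac16k(k+1)(k+2)+2$.

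\subsection{The Case of Small Degree}\label{small}
Some restriction on the degree is necessary in the statements about sublevel sets. If $k\le d$, an indefinite nonsingular form has $|S(F)|=\infty$. Also $|\Xi_\delta|\gtrsim\delta^{-N}$ for every $k$, as one sees from the polynomials of size $1/\delta$ with a regular zero in the cube, and $N>p_0$ when, for instance, $k=d\ge3$.

We do not know whether Main Theorem \ref{M1} holds for $d<k<2d$, apart from Bean's case of binary cubics. The divergence part of Main Theorem \ref{M3}(B) is proved below for all $k\ge2$. We do not prove convergence when $k<2d+2$.

\section{Spread Sets and Convex Bodies}\label{S4}

\begin{definition}
Let $0<\epsilon\le1/2$ and $\Gamma\ge2$. A Borel set $A\subset\B$ of positive measure is \emph{$(\epsilon,\Gamma)$-spread} if
\begin{equation}\label{spread}
|\{x\in A:\dist(x,H)\le t\}|\le\Gamma t^\epsilon|A|
\end{equation}
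for every affine hyperplane $H$ and every $t>0$.
\end{definition}

\begin{lemma}[Two Ends]\label{ends}
Let $A$ be a Borel set of positive measure in a convex body $\Omega_0$, and let $0<\epsilon\le1/2$. There is a convex body $\Omega\subset\Omega_0$ such that
\begin{equation}\label{mass}
|A\cap\Omega|\ge\big(\tfrac12|A|\,|\Omega_0|^{-\epsilon}\big)^{1/(1-\epsilon)},
\end{equation}
and with the following property. If $g$ is affine, $\Omega\subset g(\B)$ and $|\det g|\le C_0|\Omega|$, then $g^{-1}(A\cap\Omega)$ is $(\epsilon,\Gamma)$-spread with $\Gamma=\Gamma(d,C_0)$.
\end{lemma}
\begin{proof}
The ratio $|A\cap\Omega|/|\Omega|^\epsilon$ is at most $|\Omega_0|^{1-\epsilon}$ for convex bodies $\Omega\subset\Omega_0$. Choose $\Omega$ for which it is at least half of its supremum. Comparison with $\Omega_0$, together with $|\Omega|\ge|A\cap\Omega|$, gives \eqref{mass}.

The image under $g$ of the slab $\{\dist(x,H)\le t\}$ meets $\Omega$ in a convex set $\Omega'$ with $|\Omega'|\le C_dC_0t|\Omega|$. By the choice of $\Omega$, we have $|A\cap\Omega'|\le2(C_dC_0t)^\epsilon|A\cap\Omega|$. This is \eqref{spread}.
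\end{proof}

\begin{lemma}[Counting Convex Bodies]\label{net}
There is a countable set $\mathcal G$ of invertible affine maps, all with $|\det g|\lesssim1$, such that:
\begin{itemize}
\item[(1)] every convex body $\Omega\subset[0,1]^d$ lies in $g(\B)$ for some $g\in\mathcal G$ with $|\det g|\lesssim|\Omega|$;
\item[(2)] for $0<v\le1$, the number of $g\in\mathcal G$ with $|\det g|\ge v$ is $O(v^{-d}\log^d(2/v))$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $w\le1$ be the minimal width of $\Omega$. Permute the coordinates so that the last component of the corresponding normal vector is the largest in modulus. Then $|x_d-\ell_d(x_1,\dots,x_{d-1})|\lesssim w$ on $\Omega$, where $\ell_d$ is affine with coefficients $O(1)$. The set $\Omega-\Omega$ contains the ball of radius $w$, so $\Omega$ has a chord of length $w$ in the $x_d$ direction. By convexity, $|\Omega|\ge w|\Omega'|/d$, where $\Omega'$ is the projection of $\Omega$ along that direction.

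Repeat with $\Omega'$. After a permutation of the coordinates, we obtain
$$\Omega\subset\{x:|x_\nu-\ell_\nu(x_1,\dots,x_{\nu-1})|\le Cr_\nu\text{ for all }\nu\},\qquad r_1\cdots r_d\lesssim|\Omega|,$$
with $r_\nu\le1$. After increasing $C$, we may take each $r_\nu$ to be a power of $2$, and the $\nu$ coefficients of $\ell_\nu$ to be integer multiples of $r_\nu$ of size $O(1)$.

Let $\mathcal G$ consist of the inverses of all the maps $x\mapsto\big((x_\nu-\ell_\nu)/(C\sqrt d\,r_\nu)\big)_\nu$ of this form. Then (1) holds. For given $r_1,\dots,r_d$, the number of such maps is $\lesssim\prod r_\nu^{-\nu}\le(r_1\cdots r_d)^{-d}$, which gives (2).
\end{proof}

\section{Random Flags}\label{S5}
In this section and the next, $A$ is an $(\epsilon,\Gamma)$-spread set and $0<\theta<1$. The constants do not depend on $A$ or $\Gamma$.

\subsection{Construction of the Flag}
Put $t_0=(2d\Gamma)^{-1/\epsilon}$ and
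$$\mathcal T:=\{(x_0,\dots,x_d)\in A^{d+1}:\vol(x_0,\dots,x_d)\ge t_0^d\}.$$
This set is symmetric. If the points are chosen independently in $A$, then by \eqref{spread} each $x_l$ lies within $t_0$ of the span of its predecessors with probability at most $1/(2d)$. Hence
\begin{equation}\label{half}
|\mathcal T|\ge\tfrac12|A|^{d+1}.
\end{equation}

Let $(x_0,\dots,x_d)$ be uniformly distributed on $\mathcal T$. Let $L_l$ be the affine span of $x_0,\dots,x_l$, so that
$$\R^d=L_d\supset L_{d-1}\supset\cdots\supset L_0=\{x_0\},$$
and write $\FF_l:=(L_d,\dots,L_l)$. Since all the points lie in $\B$,
\begin{equation}\label{simplex}
2^{-d}t_0^d\le\vol(x_0,\dots,x_l)\le2^d\qquad(0\le l\le d).
\end{equation}

Given $\FF_l$, the tuple $(x_0,\dots,x_l)$ has a symmetric density $f_l$ on $L_l^{l+1}$. This follows by downward induction from $f_d=\mathbf 1_{\mathcal T}/|\mathcal T|$. Indeed, let $f_l'$ be the marginal density of $(x_0,\dots,x_{l-1})$. By \eqref{BP}, the hyperplane $L_{l-1}$ of $L_l$ has the conditional density
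$$\rho_l(H)=\int_{H^l}f_l'\cdot\vol(x_0,\dots,x_{l-1})\,d_Hx_0\cdots d_Hx_{l-1}$$
with respect to $dH$, and
\begin{equation}\label{chain}
f_{l-1}=f_l'\cdot\vol(x_0,\dots,x_{l-1})/\rho_l(L_{l-1}).
\end{equation}
The functions $f_l$ and $\rho_l$ depend on $\FF_l$, and $f_0=1$.

\begin{definition}
For $1\le l\le d$, the \emph{deficit} of the $l$-th step is $a_l:=\E\log\rho_l(L_{l-1})$.
\end{definition}

\subsection{Three Estimates for the Deficits}
\begin{lemma}[Measure]\label{Lm}
We have $-C\le a_l<\infty$ and
$$\sum_{l=1}^d\frac{a_l}{l}\le\log\frac1{|A|}+C.$$
\end{lemma}
\begin{proof}
The density $\rho_l$ is supported on the hyperplanes that meet $\B$, and these have measure $O(1)$. So $a_l\ge-C$ by \eqref{gibbs}.

Put $e_l:=\E\,h(f_l)/(l+1)$. Then $e_l\le C$ and $e_0=0$, and $e_d\ge\log|A|-1$ by \eqref{half}. Han's inequality and \eqref{chain} give
$$l\,e_l\le\E\,h(f_l')=l\,e_{l-1}-a_l+\E\log\vol(x_0,\dots,x_{l-1}).$$
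The three terms on the right are bounded above. Starting from $l=d$, we see that all of them are finite, and that $a_l/l\le e_{l-1}-e_l+C$. Now sum over $l$.
\end{proof}

Given $\FF_l$, let $H$ be a hyperplane of $L_l$ with density $\rho_l$, independent of $(x_0,\dots,x_l)$. Define
$$T_l:=\E\log\dist(x_0,H).$$

\begin{lemma}[Distance]\label{Ld}
For $1\le l\le d$,
$$T_l\ge-\frac{a_l}{\theta(l+1)}-C\log\Gamma.$$
\end{lemma}
\begin{proof}
Fix $\FF_l$ and $x_0,\dots,x_l$. For hyperplanes $H$ of $L_l$ that meet $\B$, put
$$q(H):=\prod_{j=0}^l\dist(x_j,H)^{-\theta},$$
and put $q=0$ otherwise. Take $x_0$ as the origin of $L_l$ and write $H=\{n\cdot x=b\}$, where $|n|=1$ and $|b|\le2$. Average over the dilates $s(n,b)$ with $1\le s\le2$. This gives
$$\int q\,dH\lesssim\int_{|n|\le2,\ |b|\le4}\ \prod_{j=0}^l|n\cdot x_j-b|^{-\theta}\,dn\,db,$$
where now $n$ ranges over a ball in $\R^l$. The linear map $(n,b)\mapsto(n\cdot x_j-b)_{j=0}^l$ has determinant $\pm\vol(x_0,\dots,x_l)$. Since $\theta<1$, we conclude from \eqref{simplex} that $\int q\,dH\lesssim t_0^{-d}$.

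Apply \eqref{gibbs} with $f=\rho_l$ and take expectations. This yields
$$-\theta\sum_{j=0}^l\E\log\dist(x_j,H)\le a_l+C\log\Gamma.$$
Since $f_l$ is symmetric, each of the $l+1$ expectations equals $T_l$.
\end{proof}

\begin{lemma}[Gradient]\label{Lg}
Let $P\in\PP_k$ and $R>0$. If $|P|\le1$ and $|\nabla P|\ge R/2$ on $A$, then $\log R\le a_1+C\log\Gamma$.
\end{lemma}
\begin{proof}
Let $p$ be the restriction of $P$ to the line $L_1$, parametrized by length. A non-constant $p$ takes each value at most $k$ times, so $\int_{|p|\le1}|p'|\le2k$. Apply \eqref{gibbs} with $f=\rho_1$ and $q=|p'|\mathbf 1_{\{|p|\le1\}}$ to get
$$\E\log|p'(x_0)|\le a_1+\log2k.$$
Let $H_{x_0}$ be the hyperplane through $x_0$ orthogonal to $\nabla P(x_0)$. Since $|x_1-x_0|\le2$, we have $|p'(x_0)|\ge\frac R4\dist(x_1,H_{x_0})$. By \eqref{half}, the law of $(x_0,x_1)$ is at most twice the uniform law on $A^2$. Hence \eqref{spread} gives
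$$\E\log\frac{2}{\dist(x_1,H_{x_0})}\le2\int_0^\infty\min\{1,\Gamma(2e^{-s})^\epsilon\}\,ds\le C\log\Gamma.$$
The lemma follows from these three inequalities.
\end{proof}

\section{Interpolation along Flags}\label{S6}

\subsection{Trees of Affine Subspaces}
\begin{definition}
A \emph{node of order $m$} is a sequence $(i_1,\dots,i_j)$ of non-negative integers with $0\le j\le d$ and $i_1+\cdots+i_j\le m$. A \emph{tree} $\tau$ of order $m$ assigns to each node an affine subspace $L_{i_1\cdots i_j}$ that meets $\B$. The empty node receives $\R^d$, and $L_{i_1\cdots i_j}$ is a hyperplane of its parent $L_{i_1\cdots i_{j-1}}$. The subspaces with $j=d$ are points $x_{i_1\cdots i_d}\in\B$, called the \emph{leaves}.
\end{definition}
There are $N_m$ leaves, and we write $V_m(\tau)$ for the value of $V_m$ at them. The set of trees carries the measure $d\tau$ obtained by iterating the measures $dH$. Its total mass is bounded in terms of $d$ and $m$.

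\begin{lemma}\label{Lv}
For every tree $\tau$ of order $m$,
\begin{equation}\label{prod}
V_m(\tau)=\prod_{(i_1,\dots,i_d)}\ \prod_{j=1}^d\ \prod_{0\le i<i_j}\dist\big(x_{i_1\cdots i_d},\,L_{i_1\cdots i_{j-1}i}\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $L$ be a Euclidean space of dimension $l$. Define $V_{L,n}$ in the same way as $V_n$, using orthonormal affine coordinates $z_1,\dots,z_l$ on $L$. It does not depend on the coordinates, because an isometry acts on the polynomials of degree at most $n$ with determinant $\pm1$.

Suppose that $\binom{n+l-1}{l-1}$ of the points, forming a set $X$, lie on the hyperplane $H=\{z_l=0\}$. Let $Y$ be the remaining points. The monomials divisible by $z_l$ vanish on $X$, so the matrix is block triangular, and
$$V_{L,n}(X,Y)=V_{H,n}(X)\cdot V_{L,n-1}(Y)\cdot\prod_{y\in Y}\dist(y,H).$$
Apply this to $\R^d$ with the hyperplanes $L_{(0)},L_{(1)},\dots,L_{(m)}$ in turn, where $L_{(i)}$ denotes the subspace at the node $(i)$. The leaves below this node form a tree of order $m-i$ in $L_{(i)}$. So \eqref{prod} follows by induction on the dimension.
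\end{proof}

\subsection{The Random Tree}
We grow a random tree from the root. Suppose that a subspace of dimension $l\ge1$ has been chosen, and let $\FF_l$ be the chain formed by it and its ancestors. Choose its children independently, each with density $\rho_l$. Each chain from the root to a leaf then has the law of $(L_d,\dots,L_0)$. In particular, the leaves lie in $A$ almost surely.

\begin{proposition}\label{tree}
For every $m\ge1$, the random tree of order $m$ satisfies
\begin{equation}\label{EV}
\E\log V_m(\tau)\ge-K_m\Big(\sum_{l=1}^d\frac{a_l}{\theta(l+1)}+C\log\Gamma\Big),
\end{equation}
with $C$ independent of $m$. Its density $\rho$ with respect to $d\tau$ satisfies
\begin{equation}\label{Erho}
\E\log\rho(\tau)=\sum_{l=1}^dn_la_l,\qquad n_l:=\binom{m+d-l+1}{d-l+1}.
\end{equation}
\end{proposition}
\begin{proof}
Consider a factor of \eqref{prod}, and put $l=d-j+1$. Condition on the chain $\FF_l$ that ends at $L_{i_1\cdots i_{j-1}}$. Since $i\ne i_j$, the leaf and the hyperplane in this factor are independent. The leaf has the conditional law of $x_0$, and the hyperplane has density $\rho_l$. So the logarithm of the factor has expectation $T_l$.

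For each $j$, the number of factors is the sum of $i_j$ over all leaves, which is $K_m$. Thus $\E\log V_m=K_m\sum_lT_l$, and \eqref{EV} follows from Lemma \ref{Ld}.

The density $\rho$ is a product with one factor $\rho_l$ for each subspace of dimension $l-1$ in the tree. There are $n_l$ such subspaces, which gives \eqref{Erho}.
\end{proof}

\section{Estimate of One Spread Piece}\label{S7}
In this section the constants may also depend on $\Gamma$.

\subsection{The Discriminant}
\begin{proposition}\label{P1}
Let $k\ge2d$ and $P\in\PP_k$. If $S(P)$ contains an $(\epsilon,\Gamma)$-spread set of measure $\eta$, then
$$\DD(P)\lesssim\eta^{-1+\frac1{8k}}.$$
\end{proposition}
\begin{proof}
We may assume $\DD(P)\ne0$. Put $\Lambda=\log(100/\eta)\ge2$. Integration along the coordinate lines gives $\int_{S(P)\cap\B}|\nabla P|\lesssim1$. So $|\nabla P|\lesssim1/\eta$ on half of the given set. By the pigeonhole principle, that set has a subset $A$ with $|A|\gtrsim\eta/\Lambda$ on which either $|\nabla P|\le R=1$, or $R/2\le|\nabla P|\le R$ for some $R>1$.

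The set $A$ is $(\epsilon,C\Gamma\Lambda)$-spread. Let $a_l$ be its deficits. By Lemmas \ref{Lm} and \ref{Lg},
\begin{equation}\label{two}
\sum_l\frac{a_l}l\le\log\frac1\eta+O(\log\Lambda),\qquad \log R\le a_1+O(\log\Lambda).
\end{equation}

Let $G=\nabla P$, viewed as a map of $\C^d$ of degree $k-1$. Then $A\subset G^{-1}E_R$. The supremum of $\log V_m$ over this set is at least $\E\log V_m$. So \eqref{EV}, with $m\to\infty$, gives
$$d\log d_\infty(G^{-1}E_R)\ge-\sum_l\frac{a_l}{\theta(l+1)}-O(\log\Lambda).$$
On the other hand, Theorem \ref{DR} gives
$$d\log d_\infty(G^{-1}E_R)\le-\frac{\log|\Delta(F)|}{(k-1)^d}+\frac{d\log R}{k-1}=\frac{d\log R-k\log\DD(P)}{k-1}.$$
Take $\theta=(k-1)/(k-\frac12)$ and use the second part of \eqref{two}. We obtain
$$k\log\DD(P)\le d\,a_1+\Big(k-\frac12\Big)\sum_l\frac{a_l}{l+1}+O(\log\Lambda).$$
Since $k\ge2d$, the total coefficient of $a_1$ is $d+\frac k2-\frac14\le k-\frac14$. For $l\ge2$, the coefficient of $a_l$ is less than $(k-\frac14)/l$. As $a_l\ge-C$, the first part of \eqref{two} yields
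$$k\log\DD(P)\le\Big(k-\frac14\Big)\log\frac1\eta+O(\log\Lambda).$$
The error term is at most $\frac18\log\frac1\eta+C$, and the proposition follows.
\end{proof}

\subsection{The Number of Phases}
\begin{proposition}\label{P2}
Let $k\ge2d+2$, $0<\theta<1$ and $\eta>0$. The set of $P\in\PP_k$ for which $S(P)$ contains an $(\epsilon,\Gamma)$-spread set of measure at least $\eta$ has outer measure $O(\eta^{-K/\theta})$.
\end{proposition}
\begin{proof}
Integrating over the trees of order $k$, define
$$J(P):=\int V_k(\tau)\,\mathbf 1\{\text{all leaves of $\tau$ lie in }S(P)\}\,d\tau.$$
Evaluation at the leaves is a linear map $\PP_k\to\R^N$ whose determinant has modulus $V_k(\tau)$. So by Fubini's theorem,
\begin{equation}\label{intJ}
\int_{\PP_k}J(P)\,dP\le2^N\int d\tau\lesssim1.
\end{equation}

Suppose that $A\subset S(P)$ is spread and $|A|\ge\eta$. Use the random tree of $A$. By Jensen's inequality and Proposition \ref{tree},
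\begin{equation}\label{lowJ}
\log J(P)\ge\log\E\frac{V_k(\tau)}{\rho(\tau)}\ge-\sum_{l=1}^d\Big(\frac K{\theta(l+1)}+n_l\Big)a_l-C,
\end{equation}
where $n_l$ is taken with $m=k$. We claim that $n_l\le K/(l(l+1))$. For $l=1$, this holds because $n_1=N=(d+1)K/k\le K/2$. The other cases follow by induction, since
$$\frac{n_{l+1}}{n_l}=\frac{d-l+1}{k+d-l+1}\le\frac13\le\frac l{l+2}.$$
So the coefficient of $a_l$ in \eqref{lowJ} is at most $K/(\theta l)$. Lemma \ref{Lm} now gives $J(P)\gtrsim\eta^{K/\theta}$. The proposition follows from \eqref{intJ} and Chebyshev's inequality.
\end{proof}

\section{Summation over Convex Bodies}\label{S8}
Proposition \ref{P1} controls only one piece of $S(P)$. To avoid a loss in adding the pieces, we show that all the large ones are close together. In this section $k\ge2d$, and the exponents $C_1,C_2,\dots$ depend only on $d$ and $k$.

\begin{lemma}[Rigidity]\label{rigid}
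Let $\DD(P)=1$, and let $g(x)=Ux+b$ with $|\det U|=1$. If $\|P\|\le Z$ and $\|P\circ g\|\le Z$, where $Z\ge1$, then $\|U\|+|b|\lesssim Z^{C_1}$.
\end{lemma}
\begin{proof}
Let $\omega$ be a unit vector. The forms $\partial_\nu F(x)-(\omega\cdot x)^{k-1}\partial_\nu F(\omega)$ all vanish at $\omega$, so their resultant is zero. The resultant is a polynomial in the coefficients and $|\Delta(F)|=1$. Hence
\begin{equation}\label{grad}
|\nabla F(\omega)|\gtrsim Z^{-C_2}\qquad\text{for }|\omega|=1.
\end{equation}
The same holds for $F\circ U$.

To bound $U^{\pm1}$, we may compose with orthogonal maps and assume $U=\mathrm{diag}(s_1,\dots,s_d)$ with $s_1\ge\cdots\ge s_d>0$. Interchanging $F$ and $F\circ U$ if necessary, we may also assume $s_1s_d\ge1$. At the first coordinate vector $\mathbf e_1$,
$$\partial_\nu(F\circ U)(\mathbf e_1)=s_\nu s_1^{k-1}\partial_\nu F(\mathbf e_1),\qquad s_\nu s_1^{k-1}\ge s_1^{k-2}\ge s_1.$$
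So $|\nabla F(\mathbf e_1)|\lesssim Z/s_1$, and \eqref{grad} gives $s_d^{-1}\le s_1\lesssim Z^{C_2+1}$. Thus $\|U^{\pm1}\|\lesssim Z^{C_2+1}$ in either case.

Finally, $U^T\nabla P(b)=\nabla(P\circ g)(0)$, so $|\nabla P(b)|\lesssim Z^{C_2+2}$. For $|b|\ge1$, \eqref{grad} gives
$$|\nabla P(b)|\ge cZ^{-C_2}|b|^{k-1}-CZ|b|^{k-2}.$$
These two inequalities bound $|b|$ by a constant times a power of $Z$.
\end{proof}

\begin{lemma}\label{piece}
Let $\DD(P)=1$, $0<\epsilon\le1/2$ and $M\ge1$. Suppose that a Borel set $A\subset S(P)$ lies in a convex body of volume at most $M$, and that $|A|\ge M^{-\epsilon}$. Then there are an affine map $g$ with $|\det g|=1$ and a number $r>0$ such that
$$|A\cap g(r\B)|>0,\qquad r+\|P\circ g\|\lesssim M^{C_3\epsilon}.$$
\end{lemma}
\begin{proof}
Lemma \ref{ends} gives a convex body $\Omega$ with $|A\cap\Omega|\ge\frac14M^{-4\epsilon}$. By John's theorem, $\Omega\subset g(r\B)$ with $|\det g|=1$ and $r^d\approx|\Omega|$. Put $\widetilde P(x)=P(g(rx))$. Then $\DD(\widetilde P)=r^d$, and $S(\widetilde P)$ contains an $(\epsilon,\Gamma)$-spread set of measure $\eta=|A\cap\Omega|/r^d$, with $\Gamma=\Gamma(d)$.

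Proposition \ref{P1} says that $|A\cap\Omega|=\eta r^d\lesssim\eta^{1/(8k)}$. Hence
$$\eta\gtrsim M^{-32k\epsilon},\qquad M^{-4\epsilon}\lesssim r^d\lesssim\eta^{-1}.$$
By the Remez inequality, $\|P\circ g\|\le\max\{1,r^{-k}\}\|\widetilde P\|\lesssim\max\{1,r^{-k}\}\eta^{-k}$. This proves the lemma.
\end{proof}

\begin{proposition}\label{sum}
There are $\epsilon\in(0,1/2]$ and $M_0\ge1$, depending only on $d$ and $k$, with the following property. Let $\DD(P)=1$ and put
$$\varphi(M):=\sup\{|S(P)\cap\Omega|:\Omega\text{ a convex body},\ |\Omega|\le M\}.$$
Then $|S(P)|\le\varphi(M)+M^{-\epsilon}$ for all $M\ge M_0$.
\end{proposition}
\begin{proof}
Let $\Omega_0$ be a convex body with $|\Omega_0|\le M$ and $|S(P)\cap\Omega_0|\ge M^{-\epsilon}$. Apply Lemma \ref{piece} to $S(P)\cap\Omega_0$, and call the resulting map $g_0$. Let $(g,r)$ be any pair that satisfies the bound in that lemma. Lemma \ref{rigid}, applied to $P\circ g_0$ and $g_0^{-1}\circ g$, shows that
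$$g(r\B)\subset\Omega_1:=g_0\big(CM^{C_4\epsilon}\B\big).$$
The set $A=(S(P)\cap\Omega_0)\setminus\Omega_1$ therefore misses every such $g(r\B)$. By Lemma \ref{piece} again, $|A|<M^{-\epsilon}$.

Now fix $\epsilon\le1/2$ with $dC_4\epsilon\le1/4$. For large $M$ we have $|\Omega_1|\le M^{1/2}$, and hence
$$\varphi(M)\le\varphi(M^{1/2})+M^{-\epsilon}.$$
Apply this with $M^2,M^4,M^8,\dots$ in place of $M$. Since $\varphi(M)\to|S(P)|$ as $M\to\infty$, we obtain
$$|S(P)|\le\varphi(M)+\sum_{j\ge1}M^{-2^j\epsilon}\le\varphi(M)+M^{-\epsilon}$$
for all large $M$.
\end{proof}

\section{Proof of Main Theorems \ref{M1}--\ref{M3}}\label{S9}

\subsection{Main Theorems \ref{M1} and \ref{M2}}
\begin{proof}[Proof of Main Theorem \ref{M1}]
By \eqref{cov}, we may assume $\lambda=1$ and $\DD(P)=1$. Since $\varphi(M)\le M$, Proposition \ref{sum} gives $|S(P)|\le M_0+1$. This is (A).

For (B), we have $|S(P)|=s\lesssim1$. Take $M=\max\{M_0,(3/s)^{1/\epsilon}\}$. Then $\varphi(M)\ge2s/3>M^{-\epsilon}$. So Lemma \ref{piece} applies to the intersection of $S(P)$ with a suitable convex body. It gives $g$ with $|\det g|=1$ and $\|P\circ g\|\lesssim M^{C_3\epsilon}\lesssim s^{-C_3}$.
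\end{proof}

\begin{proof}[Proof of Main Theorem \ref{M2}]
Let $D'\subset[-R,R]^d$ be semialgebraic. Define $\phi=\lambda P$ on $D'$ and $\phi=Mx_1$ on the rest of the cube. The complexity of $\phi$ is bounded in terms of $d$, $k$ and the complexity of $D'$. Apply Theorem \ref{BG} after rescaling the cube, and let $M\to\infty$. The Riemann--Lebesgue lemma gives
\begin{equation}\label{stat}
\Big|\int_{D'}e^{i\lambda P}dx\Big|\le C\sup_{\mu\in\R}|D'\cap S(\lambda P-\mu)|.
\end{equation}
Since $\DD(\lambda P-\mu)=\lambda^{d/k}\DD(P)$, the estimate follows from Main Theorem \ref{M1}.

For the limit, fix $P$ and $\lambda$. Then $|\nabla P(x)|\ge c|x|^{k-1}$ for large $|x|$. Integration along the coordinate lines shows that $S(\lambda P-\mu)$ meets $\{R\le|x|\le2R\}$ in measure $O_{P,\lambda}(R^{d-k})$ for large $R$, uniformly in $\mu$. Since $k>d$, the Cauchy criterion follows from \eqref{stat} with $D'=D\cap([-R',R']^d\setminus[-R,R]^d)$.
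\end{proof}

\subsection{The Convergence Part in Main Theorem \ref{M3}}
Recall that $p_0=K+d$. Let $0<\epsilon\le1/2$ and $P\in\Xi_\delta$. Apply Lemma \ref{ends} to $A=S(P)\cap[0,1]^d$ with $\Omega_0=[0,1]^d$. It gives $\Omega$ with $|A\cap\Omega|\ge\frac14\delta^{1+2\epsilon}$. By Lemma \ref{net}, there is $g\in\mathcal G$ with $\Omega\subset g(\B)$ and
$$v:=|\det g|\approx|\Omega|\gtrsim\delta^{1+2\epsilon}.$$
So $S(P\circ g)$ contains an $(\epsilon,\Gamma)$-spread set of measure at least $\delta^{1+2\epsilon}/(4v)$, with $\Gamma=\Gamma(d)$.

Fix $g$. The map $P\mapsto P\circ g$ multiplies measure by $v^K$. By Proposition \ref{P2}, the polynomials associated with $g$ form a set of outer measure
$$\lesssim v^{-K}\big(\delta^{1+2\epsilon}/v\big)^{-K/\theta}\lesssim\delta^{-(1+2\epsilon)K/\theta},$$
because $v\lesssim1$ and $\theta<1$. By Lemma \ref{net}, the number of possible $g$ is $O(\delta^{-(1+2\epsilon)d}\log^d(2/\delta))$. Taking $\epsilon$ near $0$ and $\theta$ near $1$, we obtain the upper bound in (A).

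Let $P_\xi$ be the phase in \eqref{tarry}, and suppose that $|I(\xi)|>C\delta$ with $C$ large. By Theorem \ref{BG}, there is $\mu$ such that $\mu\le P_\xi\le\mu+1$ on a subset of the cube of measure at least $\delta$. Then $P_\xi-c\in\Xi_\delta$ for every $c\in[\mu,\mu+1]$. Therefore, for every $\epsilon>0$,
$$|\{\xi:|I(\xi)|>C\delta\}|\le|\Xi_\delta|\lesssim\delta^{-p_0-\epsilon}.$$
Since $|I|\le1$, it follows that $I\in L^p$ for $p>p_0$. \qed

\subsection{The Divergence Part in Main Theorem \ref{M3}}
Here we need only $k\ge2$. The examples are of the usual Knapp type; compare \cite{ACK,BGZZ}. Write $x=(x_1,x')$. Let $\ell(x')$ be an affine function with constant term in $[\frac38,\frac58]$ and slopes in $[-\frac1{8d},\frac1{8d}]$, so that $\frac14\le\ell\le\frac34$ on $[0,1]^{d-1}$. For $\Lambda\ge\Lambda_0$, put
\begin{equation}\label{knapp}
P=t^k+\sum_{j=0}^{k-2}Q_j(x')t^j,\qquad t=\Lambda(x_1-\ell(x')),
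\end{equation}
where $\deg Q_j\le k-j$ and $\|Q_j\|\le c$. The constants $c\ll1$ and $\Lambda_0\gg1$ are chosen below.

\smallskip\noindent\emph{The integral.} We have
$$\int_{[0,1]^d}e^{iP}dx=\frac1\Lambda\int_{[0,1]^{d-1}}\int_{-\Lambda\ell}^{\Lambda(1-\ell)}e^{i(t^k+\sum Q_jt^j)}\,dt\,dx'.$$
Let $1\ll T\le\Lambda/4$. By van der Corput's lemma, the range $|t|\ge T$ contributes $O(1/T)$ to the inner integral. On $|t|\le T$, removing the $Q_j$ changes it by $O(cT^k)$. Also $\int_{\R}e^{it^k}dt\ne0$. Choosing $T$, then $c$, and then $\Lambda_0$, we obtain $|\int_{[0,1]^d}e^{iP}dx|\gtrsim1/\Lambda$.

\smallskip\noindent\emph{The Jacobian.} Write $P=\sum_jR_j(x')x_1^j$. Then $R_k=\Lambda^k$ and $R_{k-1}=-k\Lambda^k\ell$. For $j\le k-2$, the difference $R_j-\Lambda^jQ_j$ depends only on $\Lambda$, $\ell$ and the $Q_{j'}$ with $j'>j$. So the map $(\Lambda,\ell,Q_{k-2},\dots,Q_0)\mapsto P$ is injective and triangular. Its Jacobian is a constant multiple of $\Lambda$ to the power
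$$(k-1)+kd+\sum_{j=0}^{k-2}j\binom{k-j+d-1}{d-1}=K+d-1.$$
Here we used $K=\sum_{j=0}^kj\binom{k-j+d-1}{d-1}$. The same statements hold if we omit the constant terms of $Q_0$ and of $P$.

\smallskip It follows that
$$\int|I(\xi)|^pd\xi\gtrsim\int_{\Lambda_0}^\infty\Lambda^{p_0-1-p}\,d\Lambda=\infty\qquad\text{for }p\le p_0.$$
This completes the proof of (B).

If $c$ is small, then $|P|\le1$ at the points of the cube where $|t|\le1/2$. So $P\in\Xi_\delta$ whenever $\Lambda_0\le\Lambda\le1/\delta$. Hence $|\Xi_\delta|\gtrsim\delta^{-p_0}$ for $\delta\le1/(2\Lambda_0)$. For larger $\delta$ the same bound holds, because $\Xi_\delta$ contains a fixed neighborhood of the origin of $\PP_k$. This completes the proof of (A). \qed

\subsection{Proof of Corollary \ref{cor}}
The number $\Delta(F)$ is a non-zero integer, so $\DD(F)\ge1$. Part (A) follows from Main Theorem \ref{M1}(A).

If $|S(F)|\ge s$, then $1\le\DD(F)\lesssim1/s$ and $\DD(F)|S(F)|\ge s$. Apply Main Theorem \ref{M1}(B), take the terms of degree $k$, and rescale. We find $U\in SL_d(\R)$ for which $\|F\circ U\|$ is bounded in terms of $d$, $k$ and $s$.

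Choose finitely many integer polynomials that generate the algebra of $SL_d$-invariants of forms of degree $k$. Their values at $F$ are bounded integers. Nonsingular forms of degree at least $3$ are stable \cite[Proposition 4.2]{MFK}, so their $SL_d(\C)$-orbits are closed and are separated by the invariants. Hence the forms in (B) lie in finitely many closed orbits. By the theorem of Borel and Harish-Chandra \cite[Theorem 6.9]{BHC}, the integer points of a closed orbit form finitely many $SL_d(\mathbb Z)$-orbits. \qed

\end{document}
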